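\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathcal N}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Local formulas for Pontryagin classes in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that each rational Pontryagin class of a triangulated manifold is given
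by a local formula which can be evaluated in polynomial time. For the
$L$-classes the formula is a weighted sum of signatures of matrices built from a
link. The proof uses the cyclic cube of an algebraic Poincar\'e ad to cancel the
faces of the ad one dimension at a time. We also show that, in each dimension,
oriented bordism of triangulated smooth manifolds can be decided in polynomial
time.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to compute the rational Pontryagin classes of a
triangulated manifold, one link at a time, in polynomial time.

Our main tools are the gluing and product operations on algebraic Poincar\'e
ads, which we take from the work of Laures and McClure \cite{LM}. We include
proofs of the facts about ads that we need.

\subsection{Local formulas}

By a \emph{homology $n$-manifold} we mean a finite simplicial complex, pure of
dimension $n$, in which the link of each $j$-simplex has the rational homology
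of $S^{n-j-1}$. Every triangulation of a closed manifold is an example. By a
\emph{link} we mean an oriented homology manifold with the rational homology of
a sphere.

Thom \cite{Thom} and Rokhlin and \v Svarc \cite{RS} showed that a homology
manifold $X$ has classes $L_k(X)\in H^{4k}(X;\Q)$ which agree with Hirzebruch's
when $X$ triangulates a smooth manifold. The rational Pontryagin classes of $X$
are the usual polynomials in the $L_k(X)$. The definition uses signatures of
fibers of maps from $X$ to spheres. It does not supply a cocycle, and the
simplicial maps it needs may exist only after an enormous subdivision. It is a
classical problem to find a cocycle which can actually be computed from the
triangulation; see \cite{Gai05} for the history.

Each simplex $\sigma$ of $X$ has a dual cell $D(\sigma)$, which is a cone on the
subdivided link of $\sigma$. The dual cells span a chain complex with the
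rational homology of $X$.

\begin{definition}
Let $Q$ be a homogeneous polynomial of degree $4k>0$ in the rational Pontryagin
classes. A \emph{local formula} for $Q$ is a rational-valued function $f$ on
isomorphism classes of $(4k-1)$-dimensional links, with $f(-L)=-f(L)$, such that
for every homology manifold $X$ the cochain $D(\sigma)\mapsto f(\lk\sigma)$ is a
cocycle representing $Q(X)$.
\end{definition}

\subsection{Previous work}

Gabrielov, Gelfand and Losik \cite{GGL} gave the first combinatorial formula for
$p_1$, and Gelfand and MacPherson \cite{GM} gave formulas for all Pontryagin
classes. These formulas need auxiliary data beyond the triangulation. Levitt and
Rourke \cite{LR} proved that local formulas exist for combinatorial manifolds.
Cheeger \cite{Ch} gave a real-valued formula for $L_k$ in terms of
$\eta$-invariants of links. Ranicki and Sullivan \cite{RaS} expressed the
signature of a manifold as that of a single matrix with locally determined
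entries.

The closest results to ours are Gaifullin's. In \cite{Gai04} he found an
explicit local formula for $p_1$. To evaluate it one must simplify a
triangulated $3$-sphere by bistellar moves, and the general bounds we know for
the number of moves are exponential \cite{Mij}. In \cite{Gai08} he gave local
formulas for all $L_k$, using signatures of auxiliary complexes for which no
polynomial size bound is available. The lack of a usable formula for $p_2$ is
the obstacle to identifying the $27$-vertex manifolds of \cite{Gai24} with the
octonionic projective plane. To our knowledge, no polynomial time algorithm,
local or not, was previously known for any of the classes $p_k$.

\subsection{Ads}

An algebraic Poincar\'e ad is a chain complex which behaves like a manifold with
corners: it has faces, and each face satisfies Poincar\'e--Lefschetz duality.
Ads are the simplices of Quinn's and Ranicki's $L$-spectra \cite{Ran}. Laures
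and McClure \cite{LM} showed that they can be glued along any cell structure,
and that they have products which are well behaved before passing to homotopy.

The dual cells of an oriented homology $4k$-manifold $M$ form an ad, from which
$M$ is recovered by gluing. Suppose that we could remove all faces of dimension
less than $4k$ by local modifications. The remaining faces would be closed, and
the sum of their signatures would be a local formula for the signature of $M$.
A closed face can be removed if it is null-bordant, so the obstructions lie in
dimensions $0,4,\dots,4k-4$. They do not vanish: the $0$-dimensional faces are
points, which have signature $\pm1$.

\subsection{Our work}

We remove these obstructions by using products. The third power of an ad has an
action of $\Z/3$, and we cut it down to a neighborhood of the diagonal. The
resulting operation multiplies the total signature by one constant, and the
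signatures of the lowest faces by a different constant. Subtracting a multiple
of the original ad therefore kills the obstruction, while the total signature is
multiplied by a known nonzero number. Repeating this gives our first result.

\begin{thm}\label{ordered}
Fix $k\geq1$ and let
\[
c_k=\prod_{j=1}^k 8\,\bigl(3^{6k+2}-3^{6k+2-2j}\bigr).
\]
There is a polynomial time algorithm which takes a $(4k-1)$-dimensional link $L$
and a total order on the vertices of the cone $v*L$, and returns a symmetric
rational matrix $S(v*L)$, with the following property. For every oriented
homology $4k$-manifold $M$ and every total order on its vertices,
\[
\sign M=\frac1{c_k}\sum_{v\in M}\sign S(\st v).
\]
\end{thm}

The order can be removed by an average with polynomially many terms, and this
leads to our main theorem.

\begin{thm}\label{main}
Every homogeneous polynomial $Q$ of positive degree in the rational Pontryagin
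classes has a local formula $f$ such that $f(L)$ can be computed, exactly and
deterministically, in time polynomial in the number of simplices of $L$.
\end{thm}

\begin{cor}\label{algorithm}
{\rm(i)} For fixed $k$, a cocycle representing $p_k(X)$ can be computed in
polynomial time from the list of top-dimensional simplices of $X$. The dimension
of $X$ need not be fixed.

{\rm(ii)} For fixed $n$, one can decide in polynomial time whether two closed
oriented smooth $n$-manifolds, given by $C^1$ triangulations, are oriented
bordant.
\end{cor}

The degree of the polynomial in Theorem \ref{main} grows quickly with $k$, and
the constants are large. We do not claim that the algorithm is practical, and it
does not settle the question from \cite{Gai24}.

Several ingredients have older sources. Atiyah \cite{At} constructed Adams
operations from traces of cyclic permutations. The scaling behavior in Section
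\ref{cube} is a chain-level form of Zagier's calculation of equivariant
$L$-classes of powers \cite{Za}. Section \ref{capping} is a form of Ranicki's
algebraic surgery. The passage from the signature to $L$-classes, and the use of
orientation-reversing symmetries of links, follow \cite{LR,Gai04,Gai08}.

\subsection{Outline of the paper}

Section \ref{complexes} contains two lemmas about Poincar\'e complexes. In
Section \ref{ads} we define ads, and in Section \ref{gluing} we prove the gluing
result on which all our constructions depend.

In Section \ref{capping} we show how to remove null-bordant faces. In Section
\ref{cube} we construct the cyclic cube and calculate its effect on signatures.
These are combined in Section \ref{signature} to prove Theorem \ref{ordered}.

In Section \ref{average} we remove the order on the vertices. In Section
\ref{Lclasses} we prove Theorem \ref{main} for the $L$-classes, and in Section
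\ref{products} we deduce the general case and Corollary \ref{algorithm}.

\section{Poincar\'e complexes}\label{complexes}

All chain complexes will be finite-dimensional over $\Q$ and will have ordered
bases. Negative degrees are allowed.

We do linear algebra by Gaussian elimination, with a fixed rule for choosing
pivots. Kernels, solutions of linear systems, orthogonal bases of symmetric
forms and symplectic bases of alternating forms are then functions of the input.
They can be computed in time polynomial in its bit size (cf.\
\cite[Chapter 3]{Sch}).

An element of $C\otimes C$ is \emph{symmetric} if it is fixed by the graded
transposition.

\begin{definition}
(i) A \emph{Poincar\'e complex} of dimension $d$ is a chain complex $C$ with a
symmetric cycle $\varphi\in(C\otimes C)_d$ whose slant product is an isomorphism
$H^*(C)\to H_{d-*}(C)$.

(ii) A \emph{Poincar\'e pair} with boundary $C$, or \emph{null-bordism} of $C$,
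is a chain complex $W$ with a symmetric element $\psi\in(W\otimes W)_{d+1}$. We
require that $C$ be a subcomplex spanned by part of the basis of $W$, that
$\partial\psi=\varphi$, and that the slant product with $\psi$ be an isomorphism
$H^*(W)\to H_{d+1-*}(W/C)$.

(iii) A \emph{Lagrangian} for $C$ is a graded subspace of $H^*(C)$ which equals
its orthogonal complement for the form defined by $\varphi$.
\end{definition}

We write $-C$ for $(C,-\varphi)$ and $jC$ for the direct sum of $j$ copies of
$C$. Shifting all degrees by an even number changes the dimension by a multiple
of $4$ and changes nothing else.

Let $\Gamma=\Z/3$, with generator $g$. A Poincar\'e complex or pair of dimension
divisible by $4$ has a signature. If $\Gamma$ acts on it, preserving the
structure, it also has a $g$-signature $\sign_g$. This is the trace of $g$ on
the positive part of the middle-dimensional real form minus the trace on the
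negative part. We use three standard facts.

\begin{itemize}
\item[(S1)] Both $\sign$ and $\sign_g$ are additive when two pairs are glued
along their common boundary. This is Novikov additivity; the proof in
\cite[Section 7]{AS} uses only exact sequences and duality.
\item[(S2)] If a complex or pair is the sum of three summands permuted
cyclically by $\Gamma$, then its $g$-signature is $0$.
\item[(S3)] If $\Gamma$ acts on a Poincar\'e complex $E$, then the invariants
$E^\Gamma$ form an orthogonal summand, and
$3\sign E^\Gamma-\sign E=2\sign_gE$.
\end{itemize}

\begin{lemma}\label{null}
From a Poincar\'e complex $C$ and a Lagrangian one can compute a null-bordism in
polynomial time. If $\dim C$ is not divisible by $4$, one can also compute a
Lagrangian.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the Lagrangian. Cocycles representing a basis of $\Lambda$
define a chain map $j:C\to\Lambda^*$, where $\Lambda^*$ has zero differential.
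Let $W$ be the mapping cylinder of $j$. Since $\Lambda$ is isotropic, $\varphi$
is a boundary in $W\otimes W$. Solve $\partial\psi=\varphi$ and symmetrize
$\psi$.

We have $H^*(W)=\Lambda$, and the connecting map identifies $H_{*+1}(W/C)$ with
the annihilator of $\Lambda$ in $H_*(C)$. Under these identifications the slant
product with $\psi$ is, up to sign, the slant product with $\varphi$. It is an
isomorphism because $\Lambda=\Lambda^\perp$.

For the last statement take all the cohomology below the middle degree. If
$\dim C\equiv2\bmod4$ the middle form is alternating, and we add half of a
symplectic basis.
\end{proof}

\begin{lemma}\label{cubelemma}
Let $C$ and $D$ be Poincar\'e complexes of dimensions divisible by $4$. Suppose
that $\Gamma$ acts on $D$, and that $\lambda=\sign_gD$ is a positive integer.
Let $E=D\otimes C^{\otimes3}$, where $\Gamma$ acts on $D$ and permutes the
copies of $C$. Shift $E$ so that it has the dimension of $C$.

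{\rm(i)} $\sign_gE=\lambda\sign C$.

{\rm(ii)} The complex $4(3E^\Gamma\oplus-E\oplus-2\lambda C)$ has a Lagrangian.
For fixed $D$, one can be computed from $C$ in polynomial time.
\end{lemma}

\begin{proof}
The cohomology of $E$ is a sum of tensor products indexed by $e\in\Z^4$, where
$e$ records how far the four degrees are from the middle. The form pairs $e$
with $-e$. Since $\Gamma$ has odd order, $e$ and $-e$ are in different orbits
when $e\neq0$. Choosing one from each pair of opposite orbits gives an invariant
Lagrangian for the terms with $e\neq0$. So we need only consider the term
$H\otimes V^{\otimes3}$, where $H$ and $V$ are the middle-dimensional forms of
$D$ and $C$.

Diagonalize $V$ as $\bigoplus\langle a_i\rangle$. Then $V^{\otimes3}$ is the
orthogonal sum of the forms $\langle a_i^3\rangle\cong\langle a_i\rangle$, with
trivial action, and of forms $\langle a_ia_ja_l\rangle\otimes\Q[\Gamma]$. This
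proves (i).

It also shows that the form remaining in (ii) is an explicit orthogonal sum of
forms $\langle a_i\rangle\otimes4A$ and $\langle a_ia_ja_l\rangle\otimes4B$,
where
\[
A=3H^\Gamma\oplus-H\oplus-2\lambda\langle1\rangle,\qquad
B=3(H\otimes\Q[\Gamma])^\Gamma\oplus-(H\otimes\Q[\Gamma]).
\]
Both $A$ and $B$ have signature $0$ by (S2) and (S3). The kernel of the
signature on the Witt group of $\Q$ is annihilated by $4$
\cite[Section IV.2]{MH}, so $4A$ and $4B$ have Lagrangians. These depend only on
$D$, and can be found once and for all by exhaustive search.
\end{proof}

\section{Ads}\label{ads}

\begin{definition}
A \emph{signed poset} is a finite poset $P$ with a strictly increasing function
$p\mapsto|p|\in\Z$ and integers $[q:p]$, which vanish unless $p<q$ and
$|q|=|p|+1$. We require that $\partial q=\sum_p[q:p]\,p$ make the span $\Q[P]$
of $P$ a chain complex.
\end{definition}

\begin{example}
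The oriented cells of a regular cell complex form a signed poset, which we
denote by the same letter as the complex. An \emph{ordered complex} is a finite
simplicial complex with a total order on its vertices. This orients the
simplices and orders them lexicographically.
\end{example}

\begin{definition}\label{addef}
An \emph{$n$-dimensional $P$-ad} $F$ consists of

(i) a chain complex $C$ with a \emph{label} in $P$ for each basis element, such
that the basis elements with labels $\geq p$ span a subcomplex $C(p)$, and

(ii) symmetric elements $\varphi_p\in(C(p)\otimes C(p))_{n-|p|}$,

\noindent such that the following hold.

(a) $\sum_pp\otimes\varphi_p$ is a cycle of $\Q[P]\otimes C\otimes C$.

(b) Let $C[p]$ be the quotient of $C(p)$ by the basis elements with labels $>p$.
Then the slant product with $\varphi_p$ is an isomorphism
$H^*(C(p))\to H_{n-|p|-*}(C[p])$.
\end{definition}

We write $F(p)$ for $C(p)$ together with its labels and the $\varphi_q$ for
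$q\geq p$.

\begin{remark}
These are the ads of \cite[Section 9]{LM} with two changes. They are indexed by
the opposite poset, as in \cite{Ran}, so that $F(\sigma)$ is modeled on the dual
cell $D(\sigma)$. Also, since $2$ is invertible, we can use strictly symmetric
structures.
\end{remark}

\begin{definition}
Let $X$ be a regular cell complex and $F$ an $X$-ad.

(i) The \emph{total complex} $\Tot F$ is $C$ with the cycle $\sum_v\varphi_v$,
where $v$ runs through the vertices. It is a Poincar\'e complex by Lemma
\ref{project} below, and we write $\sign F$ for its signature.

(ii) $F$ has \emph{height} $\leq m$ if $C(\sigma)=0$ whenever $\dim\sigma>m$.
\end{definition}

If $F$ has height $\leq m$ and $\dim\sigma=m$, then $F(\sigma)$ is a Poincar\'e
complex of dimension $n-m$. If $F$ has height $\leq0$, then $\Tot F$ is the
direct sum of the $F(v)$.

\begin{definition}
For an $X$-ad $F$, let $F^3$ be the $X^3$-ad with complex $C^{\otimes3}$ and
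cycle $(\sum\sigma\otimes\varphi_\sigma)^{\otimes3}$. Here the factors are
rearranged with the Koszul signs.
\end{definition}

Condition (b) for $F^3$ follows from the K\"unneth theorem. The cyclic
permutation gives an action of $\Gamma$ on $F^3$ which covers its action on
$X^3$, and $\Tot F^3=(\Tot F)^{\otimes3}$.

\section{Gluing}\label{gluing}

In this section we glue the faces of an ad according to a pattern given by a
manifold with corners.

\begin{definition}
Let $e$ be even. A \emph{$P$-manifold of excess $e$} is a finite simplicial
complex $G$ with a \emph{type} in $P$ for each simplex, such that the following
hold.

(a) The simplices of type $\leq p$ form a subcomplex $G(p)$. It is a compact
oriented PL manifold of dimension $|p|+e$, possibly empty.

(b) The boundary of $G(p)$ consists of the simplices of type $<p$.

(c) The fundamental chains satisfy $\partial[G(q)]=\sum_p[q:p][G(p)]$.

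\noindent When $P$ is a point we also allow $G$ to be an oriented homology
manifold.
\end{definition}

Let $\Delta(G)$ be the simplicial chain complex of the barycentric subdivision
$G'$. A simplex $s$ of $G'$ is a chain $s_0<\dots<s_j$ of simplices of $G$, and
we give it the type of $s_j$. For an oriented submanifold $Z$ which is a
subcomplex of $G'$, let $\delta(Z)\in\Delta(G)^{\otimes2}$ be the symmetrized
Alexander--Whitney diagonal of its fundamental chain.

\begin{definition}
Let $F$ be a $P$-ad and $G$ a $P$-manifold. Define $F\odot G$ to be the
subcomplex of $\Delta(G)\otimes C$ spanned by the $s\otimes c$ for which the
type of $s$ is $\leq$ the label of $c$. Give it the symmetric cycle
$\sum_p\delta(G(p))\otimes\varphi_p$, with the factors rearranged.
\end{definition}

One should think of $F\odot G$ as the union of the products $G(p)\times F(p)$.

Now let $f:G\to X$ be a simplicial map to an ordered complex. Give $s\otimes c$
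the label $f(s_0)$. Let $G(p,\sigma)$ be the subcomplex of $G(p)'$ on which
$f(s_0)\geq\sigma$; this is the inverse image of $D(\sigma)$. By \cite{Co} it is
a manifold of codimension $\dim\sigma$ in $G(p)$. Its boundary is the union of
\[
\partial_P=\bigcup_{p'<p}G(p',\sigma)\quad\text{and}\quad
\partial_X=\bigcup_{\sigma'>\sigma}G(p,\sigma'),
\]
which meet along their common boundary. We orient it so that
$\sigma\times G(p,\sigma)$ has the orientation of $G(p)$. Then
$p\mapsto\sum_\sigma\sigma\otimes[G(p,\sigma)]$ is a chain map. The same
statements hold, in the sense of rational homology, when $G$ is a homology
manifold. Put
\[
\varphi'_\sigma=\sum_p\delta(G(p,\sigma))\otimes\varphi_p.
\]

Our next result is the version of \cite[Section 12]{LM} that we need.

\begin{prop}\label{glue}
Let $F$ be an $n$-dimensional $P$-ad and $G$ a $P$-manifold of excess $e$.

{\rm(i)} $F\odot G$ is a Poincar\'e complex of dimension $n+e$.

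{\rm(ii)} The labels $f(s_0)$ and the elements $\varphi'_\sigma$ define an
$X$-ad $f_*(F\odot G)$ with total complex $F\odot G$.

{\rm(iii)} Suppose that $G$ is the union of subcomplexes $G_+$ and $G_-$ which
cut each $G(p)$ along a properly embedded, two-sided submanifold of codimension
one. Then $F\odot G$ is obtained by gluing two Poincar\'e pairs $F\odot G_\pm$
along their common boundary.
\end{prop}

\begin{proof}
We prove (ii); part (i) is the case in which $X$ is a point. Condition (a) of
Definition \ref{addef} follows by applying the chain map
$p\mapsto\sum_\sigma\sigma\otimes\delta(G(p,\sigma))$ to the cycle
$\sum p\otimes\varphi_p$. The total complex is as stated because the $G(p,v)$
subdivide $G(p)$.

For condition (b), filter the source of the slant product with $\varphi'_\sigma$
by the type of $s$, and filter the target by the label of $c$. Both
differentials can only increase the index. The dual of a basis element of type
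$p$ pairs only with the summands of $\varphi'_\sigma$ indexed by $q\geq p$, and
these involve only labels $\geq q$. So the slant product preserves the
filtrations. On the quotients indexed by $p$ it is the tensor product of maps
which induce
\[
H^*(G(p,\sigma),\partial_P)\to H_*(G(p,\sigma),\partial_X)
\quad\text{and}\quad H^*(C(p))\to H_*(C[p]).
\]
The first is Lefschetz duality, and the second is an isomorphism because $F$ is
an ad. This proves (ii).

The same filtration proves (iii), with $G_\pm(p)$ in place of $G(p,\sigma)$ and
the cutting submanifold in place of $\partial_X$.
\end{proof}

\begin{lemma}\label{project}
Let $P$ be a regular cell complex and $G$ a $P$-manifold of excess $e$. Let
$\pi:G\to T$ be a simplicial map to a closed oriented $e$-manifold. Suppose that
$\pi$ induces a homology isomorphism on each $G(p)$, of degree one when $|p|=0$.
Then $\pi$ induces a homology isomorphism
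\[
F\odot G\to\Delta(T)\otimes\Tot F
\]
which preserves the symmetric cycles.
\end{lemma}

\begin{proof}
Filtering by the label of $c$ shows that the map is a homology isomorphism. The
Alexander--Whitney diagonal is natural, and $\pi$ takes the fundamental chain of
$G(p)$ to that of $T$ if $|p|=0$ and to $0$ otherwise.
\end{proof}

In particular, taking $G$ to be the barycentric subdivision of $P$ and $T$ to be
a point, we see that $\Tot F$ is a Poincar\'e complex.

\section{Capping}\label{capping}

From now on we fix $n=4k$. All ads on an ordered complex $X$ will be
$n$-dimensional, after an even shift of degrees if necessary, and $X$ will have
dimension at most $n$.

\begin{definition}
An operation $F\mapsto\widetilde F$ on $X$-ads is \emph{efficient} if, for each
simplex $\rho$, the object $\widetilde F(\rho)$ is determined by $F(\rho)$ and
the ordered closed star of $\rho$, and can be computed from them in polynomial
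time.
\end{definition}

The basis elements in our constructions are named by nested lists of vertices
and integers. We order them lexicographically. Thus only the relative order of
the vertices matters, and we obtain the same ordered basis of $F(\sigma)$
whether we compute it at $\sigma$ or at a face of $\sigma$. A composite of a
fixed number of efficient operations is efficient.

\begin{prop}\label{cap}
Let $F$ be an $X$-ad of height $\leq m$, where $m\geq1$. Suppose given a
null-bordism $W(\sigma)$ of $F(\sigma)$ for each $m$-simplex $\sigma$. Then
there is an $X$-ad $\widetilde F$ of height $\leq m-1$ with
$\sign\widetilde F=\sign F$. For each $\rho$, one can compute
$\widetilde F(\rho)$ in polynomial time from the ordered star of $\rho$, the
object $F(\rho)$, and the $W(\sigma)$ with $\sigma\geq\rho$.
\end{prop}

\begin{proof}
We may replace $X$ by its $m$-skeleton. Form a signed poset $P$ by adding to $X$
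an element $w_\sigma$ for each $m$-simplex $\sigma$. The only new relations are
$w_\sigma<\sigma$, and we put $|w_\sigma|=m-1$ and $[\sigma:w_\sigma]=-1$.
Extend $F$ to a $P$-ad $\widehat F$ by taking $\widehat F(w_\sigma)=W(\sigma)$,
with the sign of its symmetric element chosen so that Definition \ref{addef}(a)
holds.

Define a $P$-manifold $G$ of excess $0$ by
\[
G(\tau)=\tau\quad(\dim\tau<m),\qquad
G(\sigma)=\partial\sigma\times[0,1],\qquad
G(w_\sigma)=\partial\sigma\times1.
\]
Here $\partial\sigma\times0$ is identified with $\partial\sigma$, and the
product is triangulated using the order of the vertices. Let $f:G\to X$ be the
projection and put $\widetilde F=f_*(\widehat F\odot G)$. This has height
$\leq m-1$. A basis element with label $\geq\rho$ involves only types
$\tau\geq\rho$, or types $w_\sigma$ with $\sigma\geq\rho$. This gives the last
statement of the proposition.

To compare the signatures, attach a cone to each $\partial\sigma\times1$. This
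gives an $X$-manifold $\overline G$, and
$\sign F=\sign(F\odot\overline G)$ by Lemma \ref{project}. Now
$\widehat F\odot G$ is obtained from $F\odot\overline G$ by removing the pairs
$\Delta(D^m)\otimes F(\sigma)$ and gluing in the pairs
$\Delta(S^{m-1})\otimes W(\sigma)$.

The pairs removed have signature $0$, because $H_*(D^m)\to H_*(D^m,S^{m-1})$ is
zero. The pairs glued in have signature $0$, because the form on $H^*(S^{m-1})$
has a Lagrangian. The result follows from Proposition \ref{glue}(iii) and (S1).
\end{proof}

\section{The cyclic cube of an ad}\label{cube}

\begin{notation}
Let $r=3n+4$. For $m\leq n$ divisible by $4$, let $\lambda_m=3^{(r-m)/2}$.
\end{notation}

Our goal in this section is the following result.

\begin{prop}\label{psi}
There is an efficient operation which takes an $X$-ad $F$ to an $X$-ad $\Psi F$
with a label-preserving action of $\Gamma$, and which has the following
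properties.

{\rm(i)} $\sign_g\Tot\Psi F=\lambda_0\sign F$.

{\rm(ii)} Suppose that $F$ has height $\leq m$, where $m$ is divisible by $4$.
Then $\Psi F$ has height $\leq m$, and for each $m$-simplex $\sigma$ we have, up
to a shift of degrees,
\[
(\Psi F)(\sigma)=D_m\otimes F(\sigma)^{\otimes3}.
\]
Here $D_m$ is a Poincar\'e complex of dimension $2m+2r$ with an action of
$\Gamma$, which depends only on $m$ and $n$.

{\rm(iii)} $\sign_gD_m=\lambda_m$.
\end{prop}

We will obtain $\Psi F$ by gluing $F^3$ according to an $X^3$-manifold $\N$
which lies over a neighborhood of the diagonal. First we cut $X^3$ into blocks.

Let $K$ be the barycentric subdivision of the cell complex $X^3$. A vertex of
$K$ is a triple $b=(\sigma_1,\sigma_2,\sigma_3)$, and we write $\dim b$ for the
dimension of the corresponding cell. Call $b$ \emph{fixed} if
$\sigma_1=\sigma_2=\sigma_3$. The fixed vertices span the diagonal. If $b$ is
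not fixed, its \emph{phase} is the $\gamma\in\Gamma$ for which $\gamma^{-1}b$ is
lexicographically least.

The \emph{block} of $b$ is its closed star in $K'$. For $0\leq i<r$, let
$A_{i,\gamma}$ be the union of the blocks of the non-fixed vertices of dimension
$i$ and phase $\gamma$, and let $A_i=\bigcup_\gamma A_{i,\gamma}$. Distinct
vertices of the same dimension have disjoint blocks. So $A_i$ is the disjoint
union of three pieces which are permuted cyclically by $\Gamma$.

Let $N_i$ be the union of the blocks of the vertices that are fixed or have
dimension $\geq i$. Then $N_0=X^3$ and $N_i=N_{i+1}\cup A_i$. Since $r>3n$, the
set $N_r$ is the union of the blocks of the fixed vertices.

Next we close up the boundary of $N_i$, using solid tori. Let
$\omega=e^{2\pi\sqrt{-1}/3}$, and let $T$ be the torus $\C/\Z[\omega]$ with $g$
acting by $\omega$. There are three fixed points. Choose an invariant
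triangulation of $T$ and a triangulated solid torus $S$ with boundary $T$. Let
$\Theta$ be the $\Gamma$-complex obtained from $T$ by attaching three copies
$S_\gamma$ of $S$, where $S_\gamma$ is attached by $\gamma$.

\begin{definition}
For $0\leq i\leq r$, let $\N_i$ be the set of points
$(x,\theta_0,\dots,\theta_{r-1})\in N_i\times\Theta^r$ such that, for each $j$,
either

(a) $\theta_j\in T$, or

(b) $j<i$ and $(x,\theta_j)\in A_{j,\gamma}\times S_\gamma$ for some $\gamma$.

\noindent This is an invariant subcomplex of the cell complex $K'\times\Theta^r$,
and we triangulate it barycentrically. The type of a simplex is the smallest
cell of $X^3$ over which it lies. Put $\N=\N_r$.
\end{definition}

Note that $\N_0=X^3\times T^r$. Let $B_i$ be the part of $\N_i$ over $N_{i+1}$
and let $U_i$ be the part of $\N_i$ over $A_i$. Let $V_i$ be the part of
$\N_{i+1}$ on which $(x,\theta_i)\in A_{i,\gamma}\times S_\gamma$ for some
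$\gamma$.

\begin{lemma}\label{corners}
Each $\N_i$ is an $X^3$-manifold of excess $2r$. The decompositions
$\N_i=B_i\cup U_i$ and $\N_{i+1}=B_i\cup V_i$ satisfy the hypothesis of
Proposition {\rm\ref{glue}(iii)}.
\end{lemma}

We postpone the proof to the end of the section.

It remains to map $\N$ to $X$. A vertex of $\N$ is a cell $u\times\theta$, where
$u$ is a chain $t_0<\dots<t_l$ of simplices of $K$, each of which has a fixed
vertex. Let $(\sigma,\sigma,\sigma)$ be the largest fixed vertex of $t_l$, and
let $f(u\times\theta)$ be the last vertex of $\sigma$. This defines a
$\Gamma$-invariant simplicial map $f:\N\to X$ with
\begin{equation}\label{carrier}
f\bigl(\N(\sigma_1,\sigma_2,\sigma_3)\bigr)\subset
\sigma_1\cap\sigma_2\cap\sigma_3.
\end{equation}

\begin{definition}
Let $\Psi F$ be $f_*(F^3\odot\N)$, with all degrees lowered by $n+r$ so that it
is $n$-dimensional.
\end{definition}

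\begin{proof}[Proof of Proposition \ref{psi}]
By \eqref{carrier}, $(\Psi F)(\rho)$ involves only triples of simplices that
contain $\rho$. The part of $\N$ over such a triple has bounded size, and it
depends only on the order of the vertices of the three simplices. So $\Psi$ is
efficient.

Part (i). Each of $U_i$ and $V_i$ is the disjoint union of three pieces permuted
by $\Gamma$. By Lemma \ref{corners}, (S1) and (S2), the $g$-signature of
$F^3\odot\N_i$ is therefore independent of $i$. By Lemma \ref{project}, its
value for $i=0$ is the $g$-signature of
\[
\Delta(T^r)\otimes(\Tot F)^{\otimes3}.
\]
The complex $\Delta(T^r)$ is the complex $D_0$ described below. So (i) follows
from Lemma \ref{cubelemma}(i) and the case $m=0$ of (iii).

Part (ii). Suppose that a basis element $s\otimes c$ has label $\rho$, and that
$c$ has label $(\sigma_1,\sigma_2,\sigma_3)$. Then each $\sigma_i$ has dimension
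at most $m$, and it contains $\rho$ by \eqref{carrier}. So $\dim\rho\leq m$, and
in the case of equality every $\sigma_i$ equals $\rho$.

For an $m$-simplex $\sigma$, let $Z_m$ be the inverse image of the barycenter of
$\sigma$ in $\N(\sigma,\sigma,\sigma)$. It is a closed oriented PL manifold of
dimension $2m+2r$ with an action of $\Gamma$. It does not depend on $\sigma$,
because all ordered $m$-simplices are isomorphic. We take $D_m$ to be its chain
complex, with the cycle $\delta(Z_m)$.

Part (iii). We use the $G$-signature theorem for PL actions with isolated fixed
points (\cite{AS}, \cite[Section 14B]{Wall}) in the following form. Suppose that
$\Gamma$ acts on a closed oriented PL manifold of dimension $2j$, with $j$
divisible by $4$. Suppose that near each fixed point the action is PL conjugate
to multiplication by $\omega$ on $\C^j$. Then $\sign_g$ is $3^{-j/2}$ times the
number of fixed points. Here a fixed point counts as $+1$ if the orientation
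there is the complex orientation, and as $-1$ otherwise.

The fixed set of $\N(\sigma,\sigma,\sigma)$ consists of $3^r$ copies of the
diagonal $\sigma$. The interior of each copy has a neighborhood which is open in
$\sigma^3\times T^r$. Thus its normal representation is
$(\R^m\otimes\R^2)\oplus\C^r$, where $g$ rotates $\R^2$ through $2\pi/3$. Since
$m$ is divisible by $4$, the normal orientation is the complex orientation of
$\C^{m+r}$.

On each copy of $\sigma$ the map $f$ takes faces into themselves, so it has
degree one. The fixed points of $Z_m$ are the barycenters of the $m$-simplices
in these copies that map onto $\sigma$. Near such a point $Z_m$ is the dual cone
of the simplex, which is a normal slice to the fixed set. The sign of the point
is the degree of $f$ on the simplex. Hence the signed number of fixed points is
$3^r$, and
\[
\sign_gD_m=3^r\cdot3^{-(m+r)/2}=\lambda_m.\qedhere
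\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{corners}]
Fix a cell $a$ of $X^3$, and let $x_b$ be the barycentric coordinates on the
part of $K$ in $a$. The block of $b$ is the set where $x_b$ is a largest
coordinate. Let $\mu_i$ be the maximum of the $x_b$ over the vertices $b$ that
are fixed or have dimension $\geq i$.

Consider a point of $N_i\cap a$. Let $c_1,\dots,c_j$ be the non-fixed vertices
of dimension $<i$ whose blocks contain it. They lie in one simplex of $K$, so
they have different dimensions. Their coordinates are positive at the point and
can be varied independently. So the functions $y_l=\mu_i-x_{c_l}$ are part of a
local PL coordinate system which is compatible with the faces of $a$. In these
coordinates $N_i$ is given by $y_1,\dots,y_j\geq0$, and it meets the block of
$c_l$ where $y_l=0$.

It follows that, over a neighborhood of the point, $\N_i(a)$ is the product of a
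Euclidean space or half-space, copies of $T$, and $j$ copies of
\[
([0,1)\times T)\cup(0\times S).
\]
The last space is a manifold without boundary. So $\N_i(a)$ is a manifold whose
boundary is the part over $\partial a$. The orientation of
$(N_i\cap a)\times T^r$ extends over the solid tori, and these orientations have
the incidence numbers of $X^3$.

Now suppose that the point lies in $N_{i+1}$ and in the block of a non-fixed
vertex $c$ of dimension $i$. Then $\mu_{i+1}-x_c$ can be taken as a further
coordinate, and its zero set separates $B_i$ from $U_i$. In the product
description of $\N_{i+1}$, the pieces $B_i$ and $V_i$ are separated by
$0\times T$ in the factor belonging to $c$. This proves the second statement.
\end{proof}

\section{A local formula for the signature}\label{signature}

In this section we prove Theorem \ref{ordered}. Let $M$ be an oriented homology
$n$-manifold with a total order on its vertices. We construct $M$-ads
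$F_n,F_{n-1},\dots,F_0$ such that $F_m$ has height $\leq m$.

Regard $\Q$, with the cycle $1\otimes1$, as a $0$-dimensional ad on a point, and
put $F_n=\mathrm{id}_*(\Q\odot M)$. Thus $F_n(\sigma)$ is the chain complex of
$D(\sigma)$, and $\sign F_n=\sign M$.

Suppose that $F_m$ has been constructed and that $m\geq1$. There are two cases.

\emph{Case 1: $m$ is not divisible by $4$.} For each $m$-simplex $\sigma$, the
Poincar\'e complex $F_m(\sigma)$ has dimension $n-m$, which is not divisible by
$4$. Lemma \ref{null} gives a null-bordism. Let $F_{m-1}$ be the result of
applying Proposition \ref{cap}. Then $\sign F_{m-1}=\sign F_m$.

\emph{Case 2: $m$ is divisible by $4$.} Let $E=\Psi F_m$. The action of $\Gamma$
preserves labels and the symmetric elements, so $E^\Gamma$ is an orthogonal
summand of $E$ and is an ad. We give it the basis of orbit sums. Put
\[
F_m^\sharp=4\bigl(3E^\Gamma\oplus-E\oplus-2\lambda_mF_m\bigr).
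\]
This ad has height $\leq m$. By (S3) and Proposition \ref{psi}(i),
\[
\sign F_m^\sharp=8(\lambda_0-\lambda_m)\sign F_m.
\]
By Proposition \ref{psi}(ii), (iii) and Lemma \ref{cubelemma}(ii), we can
compute a Lagrangian for $F_m^\sharp(\sigma)$ from $F_m(\sigma)$, for each
$m$-simplex $\sigma$. Lemma \ref{null} gives a null-bordism. Let $F_{m-1}$ be
the result of applying Proposition \ref{cap} to $F_m^\sharp$.

In both cases the operation $F_m\mapsto F_{m-1}$ is efficient, and there are
only $n$ steps. So $F_0(v)$ is determined by the ordered oriented star of $v$,
and can be computed from it in polynomial time. Let $S(\st v)$ be a matrix for
the middle-dimensional form of $F_0(v)$. Since $F_0$ has height $\leq0$ and
$r/2=6k+2$,
\[
\sum_v\sign S(\st v)=\sign F_0
=\prod_{j=1}^k8(\lambda_0-\lambda_{4j})\cdot\sign M=c_k\sign M.
\]
Every link occurs in some $M$, namely its suspension, so $S$ is defined on all
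the required inputs. This completes the proof of Theorem \ref{ordered}. \qed

\section{Removing the order}\label{average}

Averaging over all orders would take factorial time. In this section we show
that a much smaller average is enough.

\begin{prop}\label{unordered}
There is a rational-valued function $h$ on isomorphism classes of
$(n-1)$-dimensional links, computable in polynomial time, such that
$h(-L)=-h(L)$ and
\[
\sum_{v\in M}h(\lk v)=\sign M
\]
for every oriented homology $n$-manifold $M$.
\end{prop}

For the proof we need a definition and a lemma.

\begin{definition}
A \emph{frame} at a simplex $\sigma$ of $M$ is an $n$-simplex containing
$\sigma$, together with an order on its vertices.
\end{definition}

A frame determines a total order on the vertices of $\st\sigma$ by the usual
breadth-first search. Each $(n-1)$-simplex containing $\sigma$ lies in exactly
two $n$-simplices. We carry an order across it by putting the new vertex in the
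place of the old one, and we list the vertices as they are first reached. The
search reaches all of $\st\sigma$, because connected homology manifolds are
strongly connected.

Let $Y$ be the fourth barycentric subdivision of $M$. A vertex $y$ of $Y$ lies
in the interior of a simplex of the second subdivision $M''$. This simplex is a
sequence $c_0\subset\dots\subset c_l$ of chains of simplices of $M$. Let $s(y)$
be the least member of $c_0$. Then $y$ is in the open star of $s(y)$.

\begin{lemma}\label{chain}
As $y'$ runs through the vertices of the closed star of $y$ in $Y$, the
simplices $s(y')$ form a chain.
\end{lemma}

\begin{proof}
The vertex $y$ is a chain $\kappa_0<\dots<\kappa_j$ of simplices of $M''$. Each
$y'$ is a subchain or a superchain, so its largest member contains $\kappa_0$.
Choose a vertex $w$ of $\kappa_0$; it is a chain of simplices of $M$. The chain
$c_0$ associated with $y'$ is contained in $w$, so $s(y')$ is a member of $w$.
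\end{proof}

\begin{proof}[Proof of Proposition \ref{unordered}]
For an ordered oriented vertex star $B$, put
\[
a(B)=\bigl(\sign S(B)-\sign S(-B)\bigr)/2c_k.
\]
This changes sign with the orientation. By Theorem \ref{ordered}, its sum over
the vertices of any ordered oriented homology $n$-manifold is the signature.

Choose a frame at each simplex of $M$, uniformly and independently. The frame at
$\sigma$ orders the vertices of $\st\sigma$. Hence it orders, lexicographically,
the vertices $y$ of $Y$ with $s(y)=\sigma$. Extend these orders to all vertices
of $Y$ by comparing first $\dim s(y)$, and then using any fixed order on the
simplices of $M$ of a given dimension. By Lemma \ref{chain} this last choice
does not affect the order on the closed star of any $y$.

Let $\bar a(y)$ be the expected value of $a(\st_Yy)$. The sum of the $\bar a(y)$
is $\sign M$, since this holds for each choice of frames. Let $\tau(y)$ be the
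least member of the chain in Lemma \ref{chain}, and put
\[
h(\tau)=\sum_{\tau(y)=\tau}\bar a(y).
\]
All the simplices and frames that enter into $h(\tau)$ lie in
$\st\tau=\tau*\lk\tau$. So $h(\tau)$ depends only on the oriented pair
$(\st\tau,\tau)$, and it changes sign with the orientation.

If $\dim\tau\geq1$, interchanging two vertices of $\tau$ is an
orientation-reversing automorphism of this pair, so $h(\tau)=0$. If $\tau$ is a
vertex then $h(\tau)$ is a function of its link, and this is the function we
want.

Finally, $\bar a(y)$ depends on at most $n+1$ frames, by Lemma \ref{chain}. Each
frame has at most $(n+1)!$ times as many values as there are $n$-simplices in
$\st\tau(y)$. So the expected value can be computed exactly in polynomial time.
\end{proof}

\section{The $L$-classes}\label{Lclasses}

\begin{definition}
Let $f_k(L)=h(L')$, where $L'$ is the barycentric subdivision of $L$.
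\end{definition}

In this section we prove:

\begin{thm}\label{Lthm}
$f_k$ is a local formula for $L_k$.
\end{thm}

Both $h$ and $f_k$ vanish on a link with an orientation-reversing automorphism.
In particular they vanish on a join in which one factor is the subdivided
boundary of a product of simplices of positive total dimension. We call such a
link \emph{reflective}.

\begin{lemma}\label{cells}
Let $Z$ be a regular cell complex whose cells are products of simplices, and
suppose that $Z'$ is an oriented homology $4k$-manifold. Suppose that, for each
vertex $v$, the cells properly containing $v$ form the face poset of a
simplicial complex $L_v$. Then $\sum_vf_k(L_v)=\sign Z$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{unordered} to $Z'$. The link of $v$ in $Z'$ is $L_v'$.
The link of the barycenter of a cell of positive dimension is reflective.
\end{proof}

Now let $X$ be an oriented homology manifold of dimension $m+4k$, and put
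\[
z(X)=\sum_{\dim\sigma=m}f_k(\lk\sigma)\,\sigma,
\]
where $\lk\sigma$ is oriented so that $\sigma*\lk\sigma$ has the orientation of
$X$. This chain is Poincar\'e dual to the cochain in Theorem \ref{Lthm}.

\begin{lemma}\label{cycle}
{\rm(i)} $z(X)$ is a cycle.

{\rm(ii)} Its homology class does not change when $X$ is subdivided.

{\rm(iii)} If $X\times S^j$ is triangulated as $(X\times\partial\Delta^{j+1})'$,
then $[z(X\times S^j)]=[z(X)]\times[S^j]$.
\end{lemma}

\begin{proof}
Part (i). By Lemma \ref{cells}, the coefficient of an $(m-1)$-simplex $\tau$ in
$\partial z(X)$ is $\pm\sign(\lk\tau)$. This is $0$, since $\lk\tau$ has the
rational homology of $S^{4k}$.

Part (ii). If $m=0$ this follows from Lemma \ref{cells}, applied to each
component. Otherwise let $X_1$ be a subdivision of $X$. Triangulate $X\times I$
so that the ends are $X$ and $X_1$, and attach a cone to each end. In the
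resulting complex, every simplex of positive dimension has a link in our sense.
So the $(m+1)$-chain $z$ is defined, and it is a cycle by the proof of (i). Its
terms which contain the cone points are the cones on $z(X)$ and $z(X_1)$, with
opposite signs. The remaining terms form a chain in $X\times I$ with boundary
$\pm(z(X)-z(X_1))$.

Part (iii). An $(m+j)$-simplex of the subdivision is a flag of cells. Its link
is reflective unless it is a complete flag in a cell $\sigma\times\rho$ with
$\dim\sigma=m$ and $\dim\rho=j$. In that case its link is $(\lk\sigma)'$. Thus
$z(X\times S^j)$ is the subdivision of
\[
\Bigl(\sum_\sigma f_k\bigl((\lk\sigma)'\bigr)\sigma\Bigr)\times[S^j].
\]
The same calculation without the sphere shows that the subdivision of the first
factor is $z(X')$. Now apply (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lthm}]
First let $X$ be oriented. We recall the definition of $L_k(X)$ from
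\cite[Section 20]{MS}. If $m\geq4k+2$, its Poincar\'e dual is the unique class
$\ell\in H_m(X;\Q)$ such that
\[
\langle\phi^*u,\ell\rangle=\sign\phi^{-1}(x)
\]
for every PL map $\phi:X\to S^m$ and generic $x$. Here $u$ is the generator of
$H^m(S^m)$. For smaller $m$, the class $L_k(X)$ is determined by the condition
that it pull back to $L_k(X\times S^j)$ for large $j$.

By Lemma \ref{cycle} it suffices to verify the displayed equation for
$\ell=[z(X)]$ when $\phi$ is simplicial. Let $x$ be interior to an $m$-simplex
of $S^m$. Then $Z=\phi^{-1}(x)$ has one cell for each simplex of $X$ that maps
onto this $m$-simplex, and these cells are products of simplices. The vertices
of $Z$ correspond to the $m$-simplices $\sigma$ that map isomorphically, and the
complex $L_v$ at such a vertex is $\lk\sigma$. Orient these $\sigma$ by $\phi$.
Then
\[
\langle\phi^*u,z(X)\rangle=\sum_\sigma f_k(\lk\sigma)=\sign Z
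\]
by Lemma \ref{cells}.

If $X$ is not orientable, apply this to its orientation cover, on which the
pullback of rational cochains and of rational cohomology is injective.
\end{proof}

\section{Products of $L$-classes}\label{products}

To finish the proof of Theorem \ref{main} we need cup products of cochains on
the dual cells. We obtain them by passing to the barycentric subdivision.

Let $X$ be a homology manifold. Let $D_*$ be the rational chain complex of its
dual cells, with the inner product for which the oriented dual cells are
orthonormal. The $D(\tau)$ with $\tau\geq\sigma$ span a subcomplex
$D_*(\sigma)$. It computes the homology of the cone $D(\sigma)$, so it is
acyclic.

Define a chain map $R:\Delta(X)\to D_*$ by induction on dimension. For a vertex
$\sigma$ of $X'$, let $R(\sigma)$ be the $0$-chain of least norm in
$D_*(\sigma)$ with augmentation $1$. For a simplex
$s=(\sigma_0<\dots<\sigma_j)$ with $j>0$, let $R(s)$ be the solution of least
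norm of
\[
\partial R(s)=R(\partial s),\qquad R(s)\in D_j(\sigma_0).
\]
By the acyclic carrier theorem, $R$ is homotopy inverse to the subdivision map
$D_*\to\Delta(X)$. The chain $R(s)$ is rational, and it depends only on
$\lk\sigma_0$ and the position of $s$ in it. When $\lk\sigma_0$ has bounded
dimension, $R(s)$ can be computed in polynomial time.

\begin{proof}[Proof of Theorem \ref{main}]
Write $Q$ as a polynomial in the $L_j$, and fix an order for the factors of each
monomial. Let $b_j$ be the cocycle on $D_*$ given by Theorem \ref{Lthm}. Using
the Alexander--Whitney product on $X'$, form the cocycle
\[
Q(R^*b_1,R^*b_2,\dots).
\]
It represents $Q(X)$, and so does its restriction to $D_*$. Its value on a
$4k$-dimensional cell $D(\sigma)$ involves only simplices containing $\sigma$.
So this value is a function of the oriented link of $\sigma$, and it changes
sign with the orientation. It can be computed in polynomial time, because the
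$f_j$ and $R$ can.
\end{proof}

\begin{proof}[Proof of Corollary \ref{algorithm}]
Part (i). If $X$ has dimension $d$ and $t$ top-dimensional simplices, then it
has at most $t\binom{d+1}{4k}$ simplices of codimension $4k$. Each of their
links has at most $2^{4k}t$ simplices. Now apply Theorem \ref{main}.

Part (ii). By \cite{Wall60}, the oriented bordism class is determined by the
Pontryagin and Stiefel--Whitney numbers. The former are computed by Theorem
\ref{main}. The latter are given by Wu's formula, which in fixed dimension
requires only cup-$i$ products and linear algebra over $\Z/2$.
\end{proof}

\end{document}
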